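# Special holonomy persists on a $C^0$-ball of universal radius

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g_0$ be a metric on a closed $n$-manifold with a parallel spinor on the universal cover. We prove that every metric of nonnegative scalar curvature within $C^0$-distance $\varepsilon(n)$ of $g_0$ is Ricci-flat and has the same holonomy group. The constant depends only on the dimension. Special holonomy persists in the same way on complete manifolds whose volume growth exponent is less than $2$, and this threshold is sharp. We also prove that Ricci-flat spin manifolds Gromov–Hausdorff close to a special holonomy orbifold or conifold, compatibly with the spin structures, have special holonomy.

## 1. Introduction

Manifolds are connected, without boundary and of dimension $n\ge2$, and metrics are smooth. Two metrics are *$\varepsilon$-close* if
$$e^{-\varepsilon}g_0\le g\le e^{\varepsilon}g_0 .$$

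### Known results

Let $G$ be $SU(n/2)$, $Sp(n/4)$, $G_2$ or $Spin(7)$. A *$G$-metric* is a metric with holonomy contained in $G$.

* On a closed manifold, small Ricci-flat deformations of a $G$-metric are $G$-metrics. Wang [W2] proved this case by case and asked for a general proof. Nordström [N, Theorem I] deduced it uniformly from the unobstructedness of torsion-free $G$-structures. He showed that the moduli space $\mathcal W_G$ of $G$-metrics is a smooth open subset of the Ricci-flat moduli space $\mathcal W_0$.
* Dai, Wang and Wei [DWW] extended the rigidity to nearby metrics with $\mathrm{scal}\ge0$, on simply connected irreducible closed manifolds.
* Ammann, Kröncke, Weiss and Witt [AKWW] treated all closed manifolds with a parallel spinor on the universal cover. They proved that the full holonomy group is constant along Ricci-flat deformations. In this generality, every metric with $\mathrm{scal}\ge0$ in some $C^{2,\alpha}$-neighbourhood is Ricci-flat; see [DK, §1.1], and also [SW].
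* For exponentially asymptotically cylindrical (EAC) manifolds, openness among EAC Ricci-flat metrics is due to Kovalev [K] in the Calabi–Yau case. For $G_2$ and $Spin(7)$ it is due to Nordström [N, Theorem I′].

In all these results the neighbourhood depends on the given metric. Nothing prevents it from shrinking as that metric degenerates, or as the manifold varies.

If the Dirac operator has nonzero index, every metric with $\mathrm{scal}\ge0$ has a parallel spinor. In general, however, some closeness is needed: simply connected closed $G_2$-manifolds and Calabi–Yau threefolds carry metrics of positive scalar curvature [GL].

### New results

**Theorem A.** *For every $n$ there is $\varepsilon(n)>0$ with the following property. Let $(M^n,g_0)$ be a closed manifold whose universal cover carries a nonzero parallel spinor. If $g$ is $\varepsilon(n)$-close to $g_0$ and $\mathrm{scal}_g\ge0$, then $g$ is Ricci-flat and $\mathrm{Hol}(g)$ is conjugate to $\mathrm{Hol}(g_0)$ in $O(n)$.*

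No bound on curvature, injectivity radius, volume, diameter or topology is assumed, and none on the derivatives of $g$.

Call $K\subset Spin(n)$ a *spinor stabiliser* if it is the pointwise stabiliser of a nonzero subspace of the complex spin representation. A metric on a spin manifold is a *$K$-metric* if the holonomy of its spin connection is conjugate into $K$. Such a metric has a nonzero parallel spinor, so it is Ricci-flat.

The four groups $G$ above lift to spinor stabilisers. The groups $G_2$ and $Spin(7)$ are stabilisers of a real spinor, and $SU(n/2)$ is the stabiliser of a pure spinor [LM, Ch. IV]. The group $Sp(n/4)$ is the stabiliser of the two pure spinors belonging to the complex structures $I$ and $J$. We use the spin structure induced by the $G$-structure.

**Theorem B.** *For every $n$ there is $c(n)>0$ with the following property. Let $K$ be a spinor stabiliser and $g_0$ a complete $K$-metric on a spin manifold $M^n$. Suppose that*
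$$\liminf_{r\to\infty}\ r^{-\beta}\,\mathrm{vol}_{g_0}B(o,r)<\infty\qquad\text{for some }\beta\in[1,2).$$
*If $g$ is $c(n)(2-\beta)^2$-close to $g_0$ and $\mathrm{scal}_g\ge0$, then $g$ is a $K$-metric. Moreover, the spaces of parallel spinors of $g$ and $g_0$ have the same dimension.*

The case $\beta=1$ includes closed and EAC manifolds. So in both Theorems I and I′ of [N], openness improves to a gap: *the $C^0$-distance from $\mathcal W_G$ to $\mathcal W_0\setminus\mathcal W_G$ is bounded below by a dimensional constant.* In addition, $g$ need not be assumed Ricci-flat and need not have any asymptotic limit. Theorem B also covers the Tian–Yau metrics [TY] on complements of smooth anticanonical divisors in Fano $d$-folds, where $\beta=2d/(d+1)$.

**The condition $\beta<2$ is sharp.** Let $(Y,g_Y)$ be closed with a parallel spinor. On $\mathbb R^2\times Y$ consider
$$dr^2+\big((1-t)r+t\tanh r\big)^2d\vartheta^2+g_Y,\qquad 0<t<1 .$$
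These metrics have positive scalar curvature. As $t\to0$ they converge uniformly to the product metric, which has quadratic volume growth.

The third result extends openness to singular points on the boundary of the moduli space. The terms in it are defined in §6. Locally conical spaces include all compact Riemannian orbifolds, such as Joyce's $T^7/\Gamma$ [Joy], and spaces with isolated conical singularities, such as those of [HS].

**Theorem C.** *Let closed Ricci-flat spin manifolds $(M_i^n,g_i)$ converge in the Gromov–Hausdorff sense to an $n$-dimensional locally conical space $X$. Suppose that the regular set $X_{\rm reg}$ is spin, that its metric is a $K$-metric for a spinor stabiliser $K$, and that the convergence respects spin structures. Then $g_i$ is a $K$-metric for all large $i$.*

*If $H^1(X_{\rm reg};\mathbb Z/2)=0$, the convergence automatically respects spin structures once the $M_i$ are suitably oriented.*

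For example, take the flat Calabi–Yau orbifold $T^6/\mathbb Z_3$ with $27$ singular points. The fundamental group $\mathbb Z^6\rtimes\mathbb Z_3$ of its regular set is generated by elements of order $3$. Hence *every closed Ricci-flat spin $6$-manifold sufficiently Gromov–Hausdorff close to $T^6/\mathbb Z_3$ is Calabi–Yau.*

### Method

The square of a spinor is a collection of differential forms, and closedness of a form does not depend on the metric. A weak, quadratic version of the Dirac equation therefore survives a $C^0$ change of metric (§2).

The main step (§3) shows that this equation, together with $\mathrm{scal}\ge0$, turns a spinor that is almost parallel at scale $r$ into one that is almost parallel at scale $2r$, with no loss in the constant. We then let $r\to\infty$. Closed manifolds are handled by passing to $M\times\mathbb R$.

The scale-invariant viewpoint is in the spirit of John's work on rotation and strain [Joh]. The truncation in Lemma 3 is borrowed from elliptic equations with measure data [BG]. No deformation theory is used. Theorems B and C do not use the classification of holonomy groups either, so they give a general proof of the kind Wang asked for. The smoothness and submersion statements of [N] are neither used nor reproved.

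Throughout, $C$ denotes a constant depending only on $n$, and $\mathrm{av}_Bf$ is the mean of $f$ over $B$.

## 2. Spinors and forms

Let $\Sigma_0$ be the real Clifford algebra $Cl_{n+1}$, as a left module over itself with its standard inner product. Put $\Sigma=\Sigma_0^{\oplus\dim\Sigma_0}$. As a representation of $Spin(n)$, the space $\Sigma_0\otimes\mathbb C$ is a sum of copies of the complex spin representation. A spinor stabiliser $K$ is therefore the pointwise stabiliser of $\Sigma_0^K$. Listing a basis of $\Sigma_0^K$ shows that $K$ is the stabiliser of a single unit vector of $\Sigma$.

A representation of a compact Lie group has finitely many orbit types [Br, Ch. IV]. So there are finitely many spinor stabilisers up to conjugacy. For each conjugacy class fix an orbit $\mathcal O_K\cong Spin(n)/K$ of unit vectors in $\Sigma$. Since $-1\in Spin(n)$, we have $\mathcal O_K=-\mathcal O_K$.

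On a spin manifold of dimension $m\in\{n,n+1\}$, a *spinor* will now mean a section of the real bundle $S$ with fibre $\Sigma$. The Dirac operator satisfies the Lichnerowicz formula
$$D^2=\nabla^*\nabla+\tfrac14\mathrm{scal}.$$

A metric on a spin $n$-manifold is a $K$-metric exactly when it has a parallel spinor with values in $\mathcal O_K$. Choose $\tau(n)>0$ so that the nearest-point projection onto each $\mathcal O_K$ is defined on its $\tau$-neighbourhood. This projection is equivariant, so:

**(P)** *A parallel spinor at distance less than $\tau$ from $\mathcal O_K$ projects to a parallel spinor with values in $\mathcal O_K$.*

Give $\mathrm{End}\,S$ the Hilbert–Schmidt inner product and the formally self-adjoint operator $\mathcal D\Xi=\sum_i e_i\cdot\nabla_i\Xi$. Write $\varphi\otimes\chi$ for the endomorphism $\langle\chi,\cdot\rangle\varphi$. For any $P\in\mathrm{End}\,S$,
$$\langle P,\mathcal D(\varphi\otimes\chi)\rangle=\langle P\chi,D\varphi\rangle+\sum_i\langle P\nabla_i\chi,e_i\cdot\varphi\rangle. \tag{2.1}$$

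Let $T_1,\dots,T_l$ be a basis of the endomorphisms of $\Sigma$ that commute with $Spin(m)$. Using Clifford multiplication by forms, define
$$\pi:(\Lambda^*\mathbb R^m)^{l}\to\mathrm{End}\,\Sigma,\qquad \pi(\alpha_1,\dots,\alpha_l)=\sum_j\alpha_j\cdot T_j .$$
This map is equivariant and onto. Indeed, after complexification, $Cl_m$ (for $m$ even) or its even part (for $m$ odd) is a full matrix algebra containing $Spin(m)$. The products of such an algebra with its commutant span all endomorphisms.

Fix an equivariant linear right inverse $\sigma$ of $\pi$. On a spin manifold the $T_j$ are parallel, so $\mathcal D\circ\pi=\pi\circ(d+d^*)$.

**Lemma 1.** *Let $P$ be a bounded measurable section of $\mathrm{End}\,S$. Let $\alpha',\alpha''$ be $l$-tuples of weakly closed $L^2_{\rm loc}$ forms. Then for all compactly supported $\Xi\in W^{1,2}$,*
$$\Big|\int\langle P,\mathcal D\Xi\rangle\Big|\le\int h\,|\nabla\Xi|, \tag{2.2}$$
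*where $h=C\big(|\sigma(P)-\alpha'|+|{*\sigma(P)}-\alpha''|\big)$.*

*Proof.* As distributions,
$$\mathcal DP=\pi\Big(d\big(\sigma(P)-\alpha'\big)+d^*\big(\sigma(P)-*^{-1}\alpha''\big)\Big).$$
Pair with a smooth $\Xi$ and integrate by parts. The general case follows by density. ∎

## 3. Induction on scales

In this section $(N^m,g)$ is a noncompact spin manifold with $\mathrm{scal}_g\ge0$. We assume that $\frac12\bar g\le g\le2\bar g$ for a complete metric $\bar g$ with $\mathrm{Ric}\ge0$. Balls are taken with respect to $\bar g$, and everything else with respect to $g$. We write $\Delta=\mathrm{div}\,\nabla$ on functions.

We use the following standard facts; see [SC] and [HK]. There is $\kappa=\kappa(n)>1$ such that every ball $B$, of radius $r$ say, satisfies $\mathrm{vol}(2B)\le C\,\mathrm{vol}(B)$ and
$$\big(\mathrm{av}_B|f-\mathrm{av}_Bf|^{2\kappa}\big)^{1/\kappa}\le Cr^2\,\mathrm{av}_B|\nabla f|^2\qquad (f\in W^{1,2}(B)),\tag{3.1}$$
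$$\big(\mathrm{av}_B|f|^{2\kappa}\big)^{1/\kappa}\le Cr^2\,\mathrm{av}_B|\nabla f|^2\qquad(f\in W_0^{1,2}(B)),\tag{3.2}$$
$$\sup_Bf\le C\,\mathrm{av}_{2B}f\qquad(f\ge0\text{ weakly subharmonic on }2B).\tag{3.3}$$
Noncompactness enters through (3.2). It follows from (3.1) on $3B$, because $3B\setminus B$ contains a ball of radius $r$.

Fix $p$ with $1<p<2\kappa/(\kappa+1)$. Then $p<2$ and $p<\kappa$.

**Lemma 2.** *If $v>0$ is smooth and $\Delta v\le0$ on $3B$, then $r^2\,\mathrm{av}_B|\Delta v|\le C\,\mathrm{av}_{3B}v$.*

*Proof.* Scale so that $r=1$. Put $A=\mathrm{av}_{3B}v$ and $a=(\kappa-1)/(\kappa+1)$, so that $(1-a)\kappa=1+a$. Take a cutoff $\phi$ supported in $3B$, equal to $1$ on $2B$, with $|\nabla\phi|\le C$. Testing $\Delta v\le0$ against $\phi^2v^{-a}$ gives
$$\mathrm{av}_{3B}\,\phi^2v^{-1-a}|\nabla v|^2\le C\,\mathrm{av}_{3B}\,v^{1-a}\le CA^{1-a}.$$
Applying (3.2) to $\phi v^{(1-a)/2}$ then gives $\mathrm{av}_{2B}\,v^{1+a}\le CA^{1+a}$. By Cauchy–Schwarz, $\mathrm{av}_{2B}|\nabla v|\le CA$. Finally, integrate $-\Delta v$ against a cutoff supported in $2B$ and equal to $1$ on $B$. ∎

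Fix $0<\delta\le1$ and $r_0>0$. Let $\psi$ be a measurable unit spinor, and let $P=\psi\otimes\psi$ be the orthogonal projection onto $\mathbb R\psi$. For the rest of this section we assume:

**(H)** *Inequality (2.2) holds with a function $h\ge0$ such that $\mathrm{av}_Bh^2\le\delta^2$ on every ball of radius at least $r_0$.*

**Definition.** A locally Lipschitz spinor $\chi$ on $N$ with $|\chi|\le1$ is *$r$-adapted on $U\subset N$* if, on every ball $B$ of radius $r$ centred in $U$,
$$r^2\,\mathrm{av}_B|\nabla\chi|^2\le1,\qquad \mathrm{av}_B\big(1-|P\chi|+r|P\nabla\chi|\big)\le\delta. \tag{3.4}$$

**Lemma 3 (harmonic approximation).** *Let $B$ have radius $r\ge r_0$, and let $\chi$ be $r$-adapted on $12B$. Then there is a smooth spinor $\theta$ on $B$ with $|\theta|\le C$ and*
$$\mathrm{av}_B|\theta-P\chi|^p\le C\delta^p,\qquad r^2\,\mathrm{av}_B|\nabla\theta|^2\le C\delta .$$

*Proof.* Scale so that $r=1$, and put $u=P\chi$. Norms and integrals refer to the normalised volume measure $\mu$ on $12B$. By volume doubling, (3.4) holds for averages over $12B$ with the right-hand sides multiplied by $C$.

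*Step 1: $u$ almost solves the Dirac equation.* Let $\varphi\in W_0^{1,2}(12B)$ be a bounded spinor. Insert $\Xi=\varphi\otimes\chi$ in (2.2) and use (2.1):
$$\Big|\int\langle u,D\varphi\rangle\Big|\le\int h|\nabla\varphi|+\int|\varphi|\big(h|\nabla\chi|+\sqrt m\,|P\nabla\chi|\big)\le C\delta\big(\|\nabla\varphi\|_2+\|\varphi\|_\infty\big).\tag{3.5}$$

*Step 2: projection to a harmonic spinor.* For $\xi,\varphi\in W^{1,2}_0(12B)$, the Lichnerowicz formula reads
$$\int\langle D\xi,D\varphi\rangle=\int\langle\nabla\xi,\nabla\varphi\rangle+\tfrac14\mathrm{scal}\,\langle\xi,\varphi\rangle .\tag{3.6}$$
This form is coercive, by (3.2) applied to $|\xi|$. So there is $\xi\in W^{1,2}_0(12B)$ with
$$\int\langle D\xi,D\varphi\rangle=\int\langle u,D\varphi\rangle\qquad\text{for all }\varphi\in W_0^{1,2}(12B).$$
Put $\theta=u-D\xi$. Then $D\theta=0$ weakly, so $\theta$ is smooth. Also $\theta\perp D\xi$ in $L^2$, so $\|\theta\|_2\le\|u\|_2\le1$.

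*Step 3: $\|\theta-u\|_p\le C\delta$.* For $s\ge\delta$ let $\xi_s=\xi\min(1,s/|\xi|)$. Almost everywhere, $\langle\nabla\xi,\nabla\xi_s\rangle\ge|\nabla\xi_s|^2$ and $\langle\xi,\xi_s\rangle\ge0$. Take $\varphi=\xi_s$ in (3.5) and (3.6). Since $\mathrm{scal}\ge0$, we get $\|\nabla\xi_s\|_2^2\le C\delta(\|\nabla\xi_s\|_2+s)$, and therefore
$$\|\nabla\xi_s\|_2^2\le C\delta s .$$
Applying (3.2) to $|\xi_s|$ gives $\mu\{|\xi|>s\}\le C(\delta/s)^\kappa$. Hence
$$\mu\{|\nabla\xi|>t\}\le C(\delta/s)^\kappa+C\delta s/t^2 .$$
For $t\ge\delta$ choose $s=\delta(t/\delta)^{2/(\kappa+1)}$. This gives
$$\mu\{|\nabla\xi|>t\}\le C(\delta/t)^{2\kappa/(\kappa+1)}.$$
Integrating against $pt^{p-1}dt$ gives $\|\nabla\xi\|_p\le C\delta$, which proves the claim.

*Step 4: the energy.* We have
$$\tfrac12\Delta|\theta|^2=|\nabla\theta|^2+\tfrac14\mathrm{scal}\,|\theta|^2\ge|\nabla\theta|^2 .$$
By (3.3), $|\theta|\le C$ on $6B$. Consequently
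$$\mathrm{av}_{6B}\big||\theta|^2-1\big|\le C\,\mathrm{av}_{6B}\big(|\theta-u|+1-|u|\big)\le C\delta .$$
Apply (3.3) to $(|\theta|^2-1)_+$. It gives $|\theta|^2\le1+C_1\delta$ on $3B$, with $C_1=C_1(n)>0$. The function $v=1+2C_1\delta-|\theta|^2$ is then positive and superharmonic on $3B$, and $\mathrm{av}_{3B}v\le C\delta$. Lemma 2 gives $\mathrm{av}_B|\nabla\theta|^2\le C\delta$. ∎

The point of the next lemma is that $\delta$ is the same in the hypothesis and in the conclusion.

**Lemma 4 (doubling the scale).** *There is $\delta_0(n)>0$ such that the following holds for $\delta\le\delta_0$ and $r\ge r_0$. If $\chi$ is $r$-adapted on $U$, then some spinor $\chi'$ is $2r$-adapted on $U'=\{x:B(x,15r)\subset U\}$.*

*Proof.* Choose a maximal $r/2$-separated set $\{x_j\}$ in $N$, and put $B_j=B(x_j,r)$. By volume doubling there is a Lipschitz partition of unity $\{\phi_j\}$ with $\mathrm{supp}\,\phi_j\subset B_j$ and $|\nabla\phi_j|\le C/r$. If $12B_j\subset U$, let $\theta_j$ be the spinor on $B_j$ given by Lemma 3. Otherwise put $\theta_j=0$. Define
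$$u=P\chi,\qquad\eta=\sum_j\phi_j\theta_j,\qquad\chi'=\frac{\eta}{\max(|\eta|,\frac12)} .$$
Then $\chi'$ is locally Lipschitz, $|\chi'|\le1$ and $|\nabla\chi'|\le2|\nabla\eta|$.

Let $B'=B(x,2r)$ with $x\in U'$. At most $C$ of the $B_j$ meet $B'$. Each of these has volume comparable to that of $B'$ and satisfies $12B_j\subset U$. Since $\theta_j$ and $u$ are bounded and $p<2$, Lemma 3 gives $\mathrm{av}_{B_j}|\theta_j-u|^2\le C\delta^p$. From
$$\eta-u=\sum\phi_j(\theta_j-u),\qquad\nabla\eta=\sum\phi_j\nabla\theta_j+\sum d\phi_j\otimes(\theta_j-u)$$
we obtain
$$\mathrm{av}_{B'}|\eta-u|^2\le C\delta^p,\qquad r^2\,\mathrm{av}_{B'}|\nabla\eta|^2\le C\delta.\tag{3.7}$$

Also $\mathrm{av}_{B'}(1-|u|)\le C\delta$, so $\mathrm{av}_{B'}|\eta|\ge\frac34$ if $\delta_0$ is small. Let $Z=\{|\eta|\le\frac12\}$. Applying (3.1) to $|\eta|$ gives $\mathrm{av}_{B'}\mathbf 1_Z\le C\delta^\kappa$. Thus the function $q=2|\eta-u|+\mathbf 1_Z$ satisfies
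$$\mathrm{av}_{B'}\,q^2\le C\delta^p.\tag{3.8}$$

We claim that almost everywhere
$$1-|P\chi'|\le q^2,\qquad|P\nabla\chi'|\le q\,|\nabla\chi'|.\tag{3.9}$$
On $Z$ this is clear, since $q\ge1$ there. Off $Z$ we have $|\chi'|=1$. Since $(1-P)u=0$,
$$1-\langle\psi,\chi'\rangle^2=|(1-P)\chi'|^2\le4|(1-P)\eta|^2\le q^2 .$$
This gives the first inequality. Off $Z$ we also have $\nabla_i\chi'\perp\chi'$, so
$$|\langle\psi,\nabla_i\chi'\rangle|=\big|\big\langle\psi-\langle\psi,\chi'\rangle\chi',\nabla_i\chi'\big\rangle\big|\le q\,|\nabla_i\chi'| .$$
This gives the second.

By (3.7)–(3.9) and Cauchy–Schwarz,
$$(2r)^2\,\mathrm{av}_{B'}|\nabla\chi'|^2\le C\delta,\qquad\mathrm{av}_{B'}\big(1-|P\chi'|+2r|P\nabla\chi'|\big)\le C\delta^{(p+1)/2}.$$
Since $p>1$, the right-hand sides are at most $1$ and $\delta$ respectively, once $\delta_0(n)$ is small. ∎

Write $d_\pm(\theta,\psi)=\min(|\theta-\psi|,|\theta+\psi|)$.

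**Proposition 5.** *Assume (H) with $\delta\le\delta_0$. Let $R=2^kr_0$ for an integer $k\ge0$, and suppose some spinor is $r_0$-adapted on $B(o,27R)$. Then there is a smooth spinor $\theta$ on $B=B(o,R)$ with*
$$|\theta|\le C,\qquad\mathrm{av}_B\big(R^2|\nabla\theta|^2+d_\pm(\theta,\psi)\big)\le C\delta .$$

*Proof.* Apply Lemma 4 $k$ times. Since $15(r_0+2r_0+\dots+R/2)<15R$, we obtain a spinor $\chi$ that is $R$-adapted on $12B$. Now apply Lemma 3, and note that $d_\pm(\theta,\psi)\le|\theta-P\chi|+1-|P\chi|$. ∎

**Corollary 6.** *There is $\delta_1(n)>0$ with the following property. Suppose that $N=M\times\mathbb R$ with $M^n$ closed and spin, and that $g$ and $\bar g$ are products of metrics on $M$ with $dt^2$. Suppose that $\psi$ is pulled back from a measurable spinor on $M$ with values in $\mathcal O_K$. Assume (H) with $\delta\le\delta_1$, and assume that some spinor is $r_0$-adapted on $N$.*

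*Then $(M,g)$ has a parallel spinor $\psi'$ with values in $\mathcal O_K$, and $\mathrm{av}_M\,d_\pm(\psi',\psi)\le C\delta$.*

*Proof.* If $R\ge2\,\mathrm{diam}(M,\bar g)$, then
$$M\times(t-\tfrac R2,t+\tfrac R2)\subset B((x,t),R)\subset M\times(t-R,t+R).\tag{3.10}$$
Apply Proposition 5 with $R=2^kr_0$ large, and restrict $\theta$ to a suitable slice $M\times\{t\}$. This gives a spinor $\theta_k$ on $M$ with
$$|\theta_k|\le C,\qquad \mathrm{av}_M\big(R^2|\nabla\theta_k|^2+d_\pm(\theta_k,\psi)\big)\le C\delta .$$
Let $k\to\infty$. By Rellich's theorem, a subsequence converges in $L^2$ to a parallel spinor $\theta$ with $\mathrm{av}_M\,d_\pm(\theta,\psi)\le C\delta$. The distance from $\theta$ to $\mathcal O_K$ is constant, hence at most $C\delta$. Now apply (P). ∎

## 4. Proof of Theorem B

Let $g$ be $\varepsilon$-close to $g_0$, with $\varepsilon$ small. Put $N=M$ if $M$ is noncompact. If $M$ is closed, put $N=M\times\mathbb R$ and add $dt^2$ to both metrics. Take $\bar g=g_0$, which is complete and Ricci-flat.

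**The hypotheses of §3.** Let $\psi_0$ be a $g_0$-parallel spinor with values in $\mathcal O_K$. Let $b$ be the positive $g_0$-symmetric endomorphism of $TN$ with $g(b\,\cdot,b\,\cdot)=g_0$. Then $|b-1|\le C\varepsilon$. The map $b$ identifies the orthonormal frame bundles of the two metrics, and so identifies their spinor bundles [BoG]. Let $\psi$ be the $g$-spinor corresponding to $\psi_0$, and let $P=\psi\otimes\psi$.

The tuple of forms $\alpha_0=\sigma(\psi_0\otimes\psi_0)$ is $g_0$-parallel, so $\alpha_0$ and $*_{g_0}\alpha_0$ are closed. The tuples $\sigma(P)$ and $\alpha_0$ have the same components in corresponding frames. Therefore
$$|\sigma(P)-\alpha_0|+|{*_g\sigma(P)}-*_{g_0}\alpha_0|\le C\varepsilon .$$
By Lemma 1, (H) holds with $\delta=C\varepsilon$, for every $r_0>0$.

The spinor $\psi$ is smooth and has unit length, so $|P\psi|=1$ and $P\nabla\psi=0$. Hence $\psi$ itself is $r_0$-adapted on any given bounded set once $r_0$ is small enough. How small depends on the derivatives of $g$ and $g_0$, but no constant in §3 depends on $r_0$.

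**Closed $M$.** By translation invariance, $\psi$ is $r_0$-adapted on all of $N$ for small $r_0$. Corollary 6 gives a $g$-parallel spinor $\psi'$ with values in $\mathcal O_K$ and
$$\mathrm{av}_M\,d_\pm(\psi',\psi)\le C\varepsilon.\tag{4.1}$$
So $g$ is a $K$-metric.

**Noncompact $M$.** Let $V(r)$ be the volume of $B(o,r)$, and put $\gamma=(2+\beta)/2$. The function $r^{-\gamma}V(r)$ is positive and continuous, with lower limit $0$ at infinity. Minimising it over $[1,T]$ and letting $T\to\infty$, we find radii $R_i\to\infty$ with
$$r^{-\gamma}V(r)\ge R_i^{-\gamma}V(R_i)\qquad(1\le r\le R_i).\tag{4.2}$$
Apply Proposition 5 with $R=R_i$ and $r_0=2^{-k}R_i$, where $k$ is large depending on $i$. Call the resulting spinor $\theta_i$. By (4.2),
$$r^2\,\mathrm{av}_{B(o,r)}|\nabla\theta_i|^2\le C\varepsilon\,(r/R_i)^{2-\gamma}\qquad(1\le r\le R_i).\tag{4.3}$$

The function $f_i=\mathrm{dist}(\theta_i,\mathcal O_K)$ satisfies $|\nabla f_i|\le|\nabla\theta_i|$ and $\mathrm{av}_{B(o,R_i)}f_i\le C\varepsilon$. Compare its means over successive balls $B(o,2^{-j}R_i)$, down to a radius in $[1,2)$. By (3.1), (4.3) and volume doubling,
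$$\mathrm{av}_{B(o,1)}f_i\le C\varepsilon+C\sqrt\varepsilon\sum_{j\ge0}2^{-j(2-\beta)/4}\le\frac{C\sqrt\varepsilon}{2-\beta}.$$

The $\theta_i$ are uniformly bounded, and $\nabla\theta_i\to0$ in $L^2_{\rm loc}$ by (4.3). So a subsequence converges in $L^2_{\rm loc}$ to a parallel spinor on $M$. Its constant distance from $\mathcal O_K$ is at most $C\sqrt\varepsilon/(2-\beta)$. This is less than $\tau$ if $\varepsilon=c(n)(2-\beta)^2$ with $c(n)$ small. By (P), $g$ is a $K$-metric.

**The number of parallel spinors.** Take $K$ to be the stabiliser of all parallel spinors of $g_0$. Then $g$ has at least as many independent parallel spinors as $g_0$. The metric $g$ is complete and satisfies the same growth condition. Exchanging the roles of $g$ and $g_0$ gives equality. ∎

## 5. Proof of Theorem A

Let $H=\mathrm{Hol}(g_0)\subset O(n)$, and let $L$ be its identity component. The group $\Gamma=H/L$ is finite by Cheeger–Gromoll [CG]. By the de Rham decomposition and [W1],
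$$\mathbb R^n=V_0\oplus V_1\oplus\dots\oplus V_s,\qquad L=L_1\times\dots\times L_s .$$
Here $L$ acts trivially on $V_0$, and each $L_j\subset SO(V_j)$ is a group of type $SU$, $Sp$, $G_2$ or $Spin(7)$ in its holonomy representation. For given $n$ there are finitely many such $L$ up to conjugacy. So constants depending on $L$ may be taken to depend only on $n$.

The group $L$ is simply connected, and we lift it to $Spin(n)$. Let $K$ be the pointwise stabiliser of the $L$-invariant spinors. Let $W=(\Lambda^*\mathbb R^n)^L$.

**Lemma 7.** *(a) The identity component of $K$ is $L$. (b) The pointwise stabiliser of $W$ in $O(n)$ is $L$.*

*Proof.* (a) Use the left module $Cl_n=Cl(V_0)\hat\otimes\cdots\hat\otimes Cl(V_s)$. Put $w_0=1$. For $j\ge1$ let $w_j\in Cl(V_j)$ be any even element of norm one fixed by left multiplication by $L_j$. Then $w=w_0w_1\cdots w_s$ is $L$-invariant.

Write $A\in\mathrm{Lie}\,K$ as $\sum_jA_j+\sum_{i<j}A_{ij}$, with $A_j\in\Lambda^2V_j$ and $A_{ij}\in V_i\otimes V_j$. The vectors $A_jw$ and $A_{ij}w$ are mutually orthogonal, by parity and because $A_jw_j\perp w_j$. Moreover $|A_{ij}w|=|A_{ij}|$, because $e\mapsto e\cdot w_j$ is an isometric embedding of $V_j$.

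So $Aw=0$ forces $A_{ij}=0$, $A_0=0$, and $A_jw_j=0$ for every choice of $w_j$. The complexified even part of $Cl(V_j)$ contains every irreducible summand of the spin representation, and $L_j$ is a spinor stabiliser. Hence $A_j\in\mathrm{Lie}\,L_j$.

(b) An element fixing $W$ fixes $V_0$ pointwise. It fixes the volume form of each $V_j$, so it preserves $V_j$. It also fixes the forms on $V_j$ that define $L_j$ [N, §2], so it lies in $L$. ∎

Now let $g$ be $\varepsilon$-close to $g_0$, with $\mathrm{scal}_g\ge0$ and $\varepsilon$ small in terms of $n$.

**Step 1: a parallel spinor on a finite cover.** Let $Q$ be the holonomy bundle of $g_0$, a principal $H$-bundle over $M$. Then $\hat M=Q/L$ is a closed cover of $M$ with deck group $\Gamma$.

The $L$-structure $Q\to\hat M$ defines a spin structure on $\hat M$. Choose $v\in\mathcal O_K$ with stabiliser $K$. It defines a $g_0$-parallel spinor $\psi_0$ on $\hat M$. By §4, $(\hat M,g)$ has a parallel spinor $\psi'$ with values in $\mathcal O_K$ that satisfies (4.1). In particular $g$ is Ricci-flat. By Lemma 7(a), its restricted holonomy lies in $L$, in the frames in which $\psi'=v$.

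**Step 2: parallel forms.** Let $\|\cdot\|$ be the normalised $L^2$-norm on $(\hat M,g)$. Let $\Pi$ be the orthogonal projection onto the $g$-parallel forms. We claim that every $g_0$-parallel form $\alpha$ of unit length on $\hat M$ satisfies
$$\|\alpha-\Pi\alpha\|\le C\sqrt\varepsilon.\tag{5.1}$$

The group $K$ normalises $L$, so it preserves $W$. Hence $av\mapsto aW$, for $a\in Spin(n)$, is a well-defined smooth map from $\mathcal O_K$ to a Grassmannian of $\Lambda^*\mathbb R^n$. It takes the same value at antipodal points. Through this map, $\psi'$ defines a $g$-parallel subbundle $E\subset\Lambda^*T^*\hat M$, on which the holonomy algebra of $g$ acts trivially.

The curvature term in the Weitzenböck formula for forms is symmetric, and is a quadratic expression in the action of the holonomy algebra. This is Chern's observation; see [N, §2.6]. The term therefore vanishes on $E$ and preserves $E^\perp$. So the $E$-component of any $g$-harmonic form is parallel.

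The form $\alpha$ is closed, so $\alpha=\alpha_{\rm harm}+d\nu$ with $\alpha_{\rm harm}$ harmonic for $g$. The $g$-coclosed form $*_g^{-1}*_{g_0}\alpha$ is orthogonal to $d\nu$. Hence
$$\|d\nu\|^2=\langle d\nu,\ \alpha-*_g^{-1}*_{g_0}\alpha\rangle\le C\varepsilon\|d\nu\| .$$
On the other hand, $\alpha$ takes values in the subbundle that $\psi_0$ defines in the same way. So pointwise
$$|\alpha-\mathrm{pr}_E\alpha|\le C\varepsilon+C\,d_\pm(\psi',\psi).$$
By (4.1), and since $d_\pm(\psi',\psi)\le2$, we get $\|\alpha-\mathrm{pr}_E\alpha\|\le C\sqrt\varepsilon$. Thus the parallel form $\mathrm{pr}_E\alpha_{\rm harm}$ is within $C\sqrt\varepsilon$ of $\alpha$. This proves (5.1).

**Step 3: descent to $M$.** Each $w\in W$ defines through $Q$ a $g_0$-parallel form $\iota_0(w)$ on $\hat M$. The map $\iota_0$ is $\Gamma$-equivariant. So is $\iota=\Pi\circ\iota_0$, because $\Gamma$ acts by isometries of $g$. Regard $\iota$ as a $g$-parallel section of $\mathrm{Hom}(W,\Lambda^*T^*\hat M)$.

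Let $\mathcal O'\subset\mathrm{Hom}(W,\Lambda^*\mathbb R^n)$ be the $O(n)$-orbit of the inclusion map. By Lemma 7(b), $\mathcal O'\cong O(n)/L$. Precomposition by $H$ is isometric and preserves $\mathcal O'$, on which it acts by right multiplication.

In $g$-orthonormal frames, $\iota_0$ is pointwise within $C\varepsilon$ of $\mathcal O'$. By (5.1), the constant distance from $\iota$ to $\mathcal O'$ is at most $C\sqrt\varepsilon$. For small $\varepsilon(n)$ we may therefore apply the nearest-point projection onto $\mathcal O'$, which commutes with both $O(n)$ and $H$.

The result is a $g$-parallel, $\Gamma$-equivariant section of the bundle over $\hat M$ with fibre $O(n)/L$. It descends to a $g$-parallel section of the bundle over $M$ with fibre $O(n)/H$. So $\mathrm{Hol}(g)$ is conjugate into $H$.

By Step 1, $g$ also has a parallel spinor on the universal cover. Exchanging $g$ and $g_0$ shows that $H$ is conjugate into $\mathrm{Hol}(g)$. Both groups are compact Lie groups. They therefore have the same dimension and the same number of components, and so they are conjugate. ∎

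## 6. Proof of Theorem C

For a compact metric space $X$, let $X_{\rm reg}$ be the set of points with a neighbourhood isometric to an open subset of a smooth Riemannian $n$-manifold.

We call $X$ *locally conical* of dimension $n$ if every $x\in X\setminus X_{\rm reg}$ has a neighbourhood $U$ with a bi-Lipschitz homeomorphism onto the open unit ball of a metric cone $C(Y)$, such that:

* $x$ is sent to the vertex;
* $U\cap X_{\rm reg}$ is sent onto $(0,1)\times Y_0$, where $Y_0\subset Y$ is open, dense, connected and locally isometric to a smooth Riemannian manifold.

Let $M_i\to X$ be as in Theorem C, and realise the convergence inside a compact metric space $\mathcal X$. Since $X$ has dimension $n$, the sequence does not collapse. We use the following results of Cheeger–Colding [CC] and Cheeger–Naber [CN].

* The set $X\setminus X_{\rm reg}$ has Hausdorff dimension at most $n-4$.
* We have $\mathrm{vol}\,M_i\to\mathrm{vol}\,X_{\rm reg}$, and balls of radius $r$ in $X$ have volume at most $Cr^n$.
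* There are connected open sets $U_i$ exhausting $X_{\rm reg}$ and embeddings $\Phi_i:U_i\to M_i$. On compact sets, $\Phi_i^*g_i\to g_X$ smoothly and $d_{\mathcal X}(\Phi_i(x),x)\to0$ uniformly.

The convergence *respects spin structures* if the $\Phi_i$ can be chosen to preserve orientations and spin structures.

Suppose that $H^1(X_{\rm reg};\mathbb Z/2)=0$, and orient $M_i$ so that $\Phi_i$ preserves orientation. For any compact smooth domain $A\subset X_{\rm reg}$, the map $H_1(A;\mathbb Z/2)\to H_1(U_i;\mathbb Z/2)$ vanishes for large $i$. The two spin structures on $U_i$ then agree on $A$. Shrinking the $U_i$ proves the last sentence of Theorem C.

A *cutoff* is a compactly supported Lipschitz function $\zeta:X_{\rm reg}\to[0,1]$. For large $i$ we transplant objects defined near $\mathrm{supp}\,\zeta$ to $M_i$ by $\Phi_i$. Multiples of $\zeta$ are extended by zero.

**Lemma 8.** *Let $\alpha$ be a bounded closed form on $X_{\rm reg}$. There is a constant $C_\alpha$ with the following property. For every cutoff $\zeta$ and all sufficiently large $i$, there is a weakly closed form $\alpha_i$ on $M_i$ with*
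$$|\alpha_i-\zeta\alpha|\le C_\alpha(1-\zeta+|d\zeta|)\quad\text{almost everywhere.}$$

*Proof.* In degree $0$ the form $\alpha$ is a constant, and we take the same constant on $M_i$. So let $\alpha$ have degree $k\ge1$.

*Step 1: a de Rham theorem on $X$.* For open $U\subset X$, consider the measurable forms on $U\cap X_{\rm reg}$ which, together with their weak exterior derivatives, are bounded near each point of $U$. They form a complex of sheaves $\mathcal F^*$ on $X$. These sheaves are modules over the Lipschitz functions, hence fine. They are also invariant under bi-Lipschitz changes of coordinates.

We check that $\mathcal F^*$ resolves the constant sheaf $\mathbb R$. At regular points this is the usual Poincaré lemma for bounded forms. In a cone chart, closed functions are constant because $Y_0$ is connected. A bounded closed form of degree $j\ge1$ can be written $dr\wedge a(r)+b(r)$, with
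$$|a|_Y=O(r^{j-1}),\qquad|b|_Y=O(r^j),\qquad\partial_rb=d_Ya .$$
It has the bounded primitive $\int_0^ra(s)\,ds$.

So $\mathcal F^*(X)$ computes the real Čech cohomology of $X$. Represent the class of $\alpha$ by a Čech cocycle $c$ of a finite open cover $\{O_a\}_{a=1}^J$. The Čech–de Rham formula [BT, §9] gives, after possibly changing the sign of $c$,
$$\alpha=\sum c_{a_0\dots a_k}\,f_{a_0}\,df_{a_1}\wedge\dots\wedge df_{a_k}+d\nu\tag{6.1}$$
for some $\nu\in\mathcal F^{k-1}(X)$. Here $\{f_a\}$ is any Lipschitz partition of unity subordinate to the cover.

*Step 2: writing the sum as a pull-back.* Let $F=(F_a):X\to\mathbb R^J$ be one such partition of unity. Let $\Omega$ be the open $\frac1{2J}$-neighbourhood of $F(X)$ in the maximum norm. Choose a smooth function $\lambda\ge0$ on $\mathbb R$ vanishing exactly on $(-\infty,\frac1{2J}]$. On $\Omega$ define
$$\phi_a(y)=\frac{\lambda(y_a)}{\sum_b\lambda(y_b)},\qquad\omega=\sum c_{a_0\dots a_k}\,\phi_{a_0}\,d\phi_{a_1}\wedge\dots\wedge d\phi_{a_k}.$$
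The denominator is positive, because every point of $F(X)$ has a coordinate at least $1/J$.

If the supports of several $\phi_a$ meet in $\Omega$, then the corresponding sets $O_a$ meet. The cocycle condition therefore gives $d\omega=0$. Taking $f_a=\phi_a\circ F$ in (6.1), we get
$$\alpha=F^*\omega+d\nu .$$

*Step 3: transplanting.* Extend $F$ to a Lipschitz map $\tilde F:\mathcal X\to\mathbb R^J$. On $M_i$ put
$$F_i=\zeta F+(1-\zeta)\tilde F,\qquad\alpha_i=F_i^*\omega+d(\zeta\nu).$$
On the transplanted support of $\zeta$, the difference $F-\tilde F$ tends to zero uniformly as $i\to\infty$. So for large $i$, the image of $F_i$ lies in a fixed compact subset of $\Omega$, and $|dF_i|$ is bounded independently of $\zeta$.

The form $\alpha_i$ is weakly closed, since pull-back by a Lipschitz map commutes with $d$. On $\mathrm{supp}\,\zeta$ we have
$$|F_i-F|+|dF_i-dF|\le C_\alpha(1-\zeta+|d\zeta|).$$
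The estimate now follows from $\alpha_i-\zeta\alpha=F_i^*\omega-\zeta F^*\omega+d\zeta\wedge\nu$. ∎

**Proof of Theorem C.** First we show that
$$e(\zeta)=\mathrm{av}_{X_{\rm reg}}\big(1-\zeta+|d\zeta|^2\big)$$
can be made arbitrarily small. Cover the compact singular set by finitely many balls $B(x_j,r_j)$ with $\sum r_j^{n-2}$ as small as we wish. Let $\zeta_j$ be an $r_j^{-1}$-Lipschitz function with values in $[0,1]$, equal to $0$ on $B(x_j,r_j)$ and to $1$ outside $B(x_j,2r_j)$. Then $\zeta=\min_j\zeta_j$ has small $e(\zeta)$. If the singular set is empty, take $\zeta=1$.

For fixed $\zeta$, volume convergence gives
$$\mathrm{av}_{M_i}\big(1-\zeta+|d\zeta|^2\big)\to e(\zeta).\tag{6.2}$$

Let $\psi_X$ be a parallel spinor on $X_{\rm reg}$ with values in $\mathcal O_K$. Since $\Phi_i$ preserves spin structures, we may transplant $\psi_X$ to $M_i$ near $\mathrm{supp}\,\zeta$, identifying spinor bundles as in §4. Extend it arbitrarily to a measurable spinor $\psi_i$ on $M_i$ with values in $\mathcal O_K$. On $\mathrm{supp}\,\zeta$ we have $\nabla\psi_i\to0$ uniformly.

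We apply Corollary 6 to $M_i\times\mathbb R$, with
$$g=\bar g=g_i+dt^2,\qquad P=\psi_i\otimes\psi_i,\qquad\delta=\delta_1(n),\qquad r_0=2\sup_i\mathrm{diam}\,M_i .$$

On $X_{\rm reg}\times\mathbb R$, each entry of $\sigma(\psi_X\otimes\psi_X)$ and of its Hodge dual has the form $\alpha^1+dt\wedge\alpha^2$, with $\alpha^1,\alpha^2$ parallel on $X_{\rm reg}$. Apply Lemma 8 to these finitely many forms, and then apply Lemma 1. This gives (2.2) with a $t$-independent function
$$h_i\le C_X(1-\zeta+|d\zeta|)+o(1)\qquad(i\to\infty),$$
where $C_X$ does not depend on $\zeta$.

The Lipschitz spinor $\chi_i=\zeta\psi_i$ satisfies
$$1-|P\chi_i|=1-\zeta,\qquad|\nabla\chi_i|\le|d\zeta|+o(1).$$

By (3.10), the mean of a nonnegative $t$-independent function over a ball of radius at least $r_0$ is at most twice its mean over $M_i$. Choose $\zeta$ with $e(\zeta)$ small in terms of $C_X$, $r_0$ and $\delta_1$. By (6.2), for all large $i$, hypothesis (H) holds and $\chi_i$ is $r_0$-adapted on $M_i\times\mathbb R$. Corollary 6 shows that $g_i$ is a $K$-metric. ∎
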